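# The admissible dual of the infinite-dimensional classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible admissible unitary representations of all classical $(G,K)$-pairs of infinite rank: the ten compact pairs, their ten noncompact duals, and the ten Cartan motion groups. All of them come from Fock representations by Howe duality, as Olshanski conjectured. Every admissible factor representation is of type I. The proof is uniform and does not use the classification of spherical functions.

## 1. Introduction

Ueda's papers [U] extend Olshanski's theory of spherical representations to $C^*$-flows. The model case is the pair $(U(\infty)\times U(\infty),U(\infty))$, whose irreducible spherical representations correspond to the extreme characters of $U(\infty)$. Spherical representations are not closed under tensor products. The natural category containing them consists of the *admissible* representations, and the basic problem is to find its irreducible objects.

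Olshanski [O2] constructed irreducible admissible representations by Howe duality and conjectured that his list is complete; see also [O3] and [Nee]. The best previous results are these.

- The **spherical** representations are classified. For $U(\infty)$ this is the Edrei–Voiculescu theorem [V, VK, B]. For the other pairs see [O2, P, OO].
- The admissible dual is known for pairs of **finite rank** (Olshanski [O1]).
- In infinite rank it is known for the **three complex groups** $GL(\infty,\mathbb C)$, $O(\infty,\mathbb C)$ and $Sp(\infty,\mathbb C)$ (Nessonov [Nes]).
- The analogous conjecture for the **infinite symmetric group** was proved by Okounkov [Ok].

To my knowledge, the other seventeen compact and noncompact pairs were open, including $U(\infty)\times U(\infty)$. We settle all of them, together with the motion groups. We work with connected groups and their universal covers, and do not treat $q$-deformations.

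### 1.1. The pairs

Let $\mathcal A=\mathcal A_0\oplus\mathcal A_0u$ be one of the $\mathbb Z/2$-graded real $*$-algebras below. The odd element $u$ is unitary, and $\varepsilon:=-u^2=\pm1$. In the table, "flip" means $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The last two columns are explained in §1.2.

| $\mathcal A\supset\mathcal A_0$ | $u$ | compact $G/K$ | noncompact $G$ | $t>0$ | $t=0$ |
|---|---|---|---|---|---|
| $\mathbb C\supset\mathbb R$ | $i$ | $U/SO$ | $GL^+(\mathbb R)$ | O, O | O |
| $\mathbb C^2\supset\mathbb C$ | $(1,-1)$ | $U^2/U$ | $GL(\mathbb C)$ | U, U | U |
| $\mathbb H\otimes\mathbb C\supset\mathbb H$ | $1\otimes i$ | $U/Sp$ | $GL(\mathbb H)$ | Sp, Sp | Sp |
| $\mathbb R^2\supset\mathbb R$ | $(1,-1)$ | $SO^2/SO$ | $SO(\mathbb C)$ | U | Sp |
| $\mathbb H^2\supset\mathbb H$ | $(1,-1)$ | $Sp^2/Sp$ | $Sp(\mathbb C)$ | U | O |
| $M_2(\mathbb R)\supset\mathbb R^2$ | flip | $SO/SO^2$ | $SO_0(\infty,\infty)$ | O | U |
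| $M_2(\mathbb C)\supset\mathbb C^2$ | flip | $U/U^2$ | $U(\infty,\infty)$ | U | U, U |
| $M_2(\mathbb H)\supset\mathbb H^2$ | flip | $Sp/Sp^2$ | $Sp(\infty,\infty)$ | Sp | U |
| $\mathbb H\supset\mathbb C$ | $j$ | $Sp/U$ | $Sp(\mathbb R)$ | O | O, O |
| $M_2(\mathbb R)\supset\mathbb C$ | flip | $SO/U$ | $SO^*$ | Sp | Sp, Sp |

Fix $\kappa\in\{1,-1,0\}$. Put $a\circ b=\kappa ab$ if $a,b$ are both odd, and $a\circ b=ab$ if one of them is even. Let $\mathfrak g(n)$ be the skew-Hermitian $n\times n$ matrices over $\mathcal A$, with the commutator for $\circ$. Let $\mathfrak k(n)$ consist of those with even entries. The values $\kappa=1,-1,0$ give the compact pairs, the noncompact pairs and the motion groups.

Let $\tilde G(n)$ be the simply connected group of $\mathfrak g(n)$. Put $\tilde G=\varinjlim\tilde G(n)$, $\mathfrak g=\bigcup\mathfrak g(n)$ and $\mathfrak k=\bigcup\mathfrak k(n)$. Representations are unitary and continuous on each $\tilde G(n)$.

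For finite $S\subset\mathbb N$, let $K_S\subset\tilde G$ be generated by the exponentials of the elements of $\mathfrak k$ whose rows and columns in $S$ vanish. A representation on $H$ is **admissible** if $\bigcup_SH^{K_S}$ is dense.

### 1.2. The parameters

Let $A=A_0\oplus A_1$ be the $C^*$-algebra $\mathcal A\otimes_{\mathbb R}\mathbb C$, with its original product. Let $\vartheta$ be its grading automorphism. Let $*$ and $\tau$ be the antilinear and linear extensions of the involution of $\mathcal A$. The formula
$$a'=u^{-1}\vartheta(a)^\tau u$$
defines an involutive anti-automorphism commuting with $*$, and $u'=\varepsilon u=-u^{-1}$.

For a real variable $t$, put
$$\mathcal T=A_0[t^2]\oplus tA_1[t^2]\subset A[t],\qquad h=t^2-\kappa ,$$
and extend $'$ coefficientwise. The set of irreducible $*$-representations $(\sigma,V_\sigma)$ of $\mathcal T$ is
$$\Sigma=\widehat{A_0}\ \sqcup\ \big((0,\infty)\times\widehat A\big),$$
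given by evaluation at $t=0$ and at $t>0$. Call $\sigma$ *regular* if the scalar $h_\sigma=\sigma(h)$ is nonzero, and *singular* otherwise.

Let $\sigma'$ be the class of $f\mapsto\sigma(f')^{\mathsf T}$. Up to a phase, there is a unique tensor $\omega_\sigma\in V_\sigma\otimes V_{\sigma'}$ whose matrix is unitary and which satisfies
$$(f\otimes1)\omega_\sigma=(1\otimes f')\omega_\sigma\qquad(f\in\mathcal T).$$
If $\sigma=\sigma'$, then $\omega_\sigma$ is symmetric or skew; put $\theta_\sigma=1$ or $-1$ accordingly.

A regular $\sigma$ has *type U* if $\sigma\ne\sigma'$. Otherwise it has *type O* if $\varepsilon\theta_\sigma h_\sigma>0$, and *type Sp* if $\varepsilon\theta_\sigma h_\sigma<0$. The table lists the types of the orbits $\{\sigma,\sigma'\}$ over a given $t$ when $h>0$. When $h<0$, interchange O and Sp.

A **parameter** is a triple $(c,\nu,\Lambda)$ as follows.

**(a)** $c$ is a trace on $A$ that vanishes on $A_0$, with $c(a^\tau)=-c(a)$ and $c(a^*)=\overline{c(a)}$. It defines a unitary character $\chi_c$ of $\tilde G$ with differential $\frac12c\circ\operatorname{Tr}$. Such $c$ form a real line in the first three rows of the table, and $c=0$ in the others.

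**(b)** $\nu:\Sigma\to[0,\infty)$ satisfies three conditions.

- (P1) $\sum_\sigma\nu_\sigma<\infty$ and $\nu_{\sigma'}=\nu_\sigma$.
- (P2) On $\widehat{A_0}$, $\nu$ is invariant under conjugation by $u$.
- (P3) For regular $\sigma$, the number $k_\sigma=\nu_\sigma/|h_\sigma|$ is an integer, and it is even in type Sp.

Then $t$ is bounded on the support of $\nu$. We identify $\nu$ with the trace $\sum\nu_\sigma\operatorname{tr}\sigma(\cdot)$ on $\mathcal T$. In these terms, (P2) says that $\nu(uau^{-1})=\nu(a)$ for $a\in A_0$.

Let $\mathcal G_\nu$ be the product, over the regular orbits $\{\sigma,\sigma'\}$, of the compact groups $U(k_\sigma)$, $O(k_\sigma)$ or $USp(k_\sigma)$, according to type.

**(c)** $\Lambda=(\lambda_\sigma)_{\sigma\in\Sigma}$ is a family of partitions, almost all empty. Write $\ell_i(\lambda)$ for the length of the $i$th column of $\lambda$. At each regular $\sigma$ we require
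$$
k_\sigma\ \ge\ \begin{cases}\ell_1(\lambda_\sigma)+\ell_1(\lambda_{\sigma'})&\text{in type U},\\ \ell_1(\lambda_\sigma)+\ell_2(\lambda_\sigma)&\text{in type O},\\ 2\ell_1(\lambda_\sigma)&\text{in type Sp}.\end{cases}\tag{1}
$$
Thus the regular part of $\Lambda$ is the usual label of an irreducible representation $\rho_\Lambda$ of $\mathcal G_\nu$. The partitions at singular points are arbitrary.

### 1.3. Results

**Theorem.** *The following hold for each of the thirty pairs.*

1. *Each parameter defines an irreducible admissible representation of $\tilde G$,*
$$T_{c,\nu,\Lambda}=\chi_c\otimes\operatorname{Hom}_{\mathcal G_\nu}(\rho_\Lambda,\mathcal F_\nu)\otimes\mathcal P_\nu\otimes\mathcal S_\Lambda .$$
*Different parameters give inequivalent representations.*
2. *Every irreducible admissible representation is one of these. Every admissible factor representation is a multiple of one of these. The tensor product of two of them is a direct sum of irreducibles.*
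3. *$T_{c,\nu,\Lambda}$ is spherical if and only if $\Lambda$ is empty. It descends to $G$ if and only if $T_{c,\nu,\emptyset}$ does, which is always the case for $\kappa\le0$.*

The factors are constructed in §5. The space $\mathcal F_\nu$ is a boson–fermion Fock space on which $\mathfrak g$ acts by quadratic operators, and $\mathcal G_\nu$ generates the commutant. The Gaussian representation $\mathcal P_\nu$ and the tensor representation $\mathcal S_\Lambda$ depend only on the singular parts of $\nu$ and $\Lambda$. Both are trivial for $\kappa=-1$.

Parts 1 and 2 give the completeness of the Howe-duality construction conjectured by Olshanski. We use a uniform parametrization in place of the case-by-case notation of [O2].

The type I statement concerns $\tilde G$ itself. The introduction of [Nee] mentions admissible factor representations not of type I. By part 2 there are none for these pairs, although non-type-I factors do arise on restriction to one factor of $U(\infty)\times U(\infty)$.

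For the model case, recall that the extreme characters of $U(\infty)$ are $\det\Phi(g)$, where
$$\Phi(\zeta)=e^{\gamma^+(\zeta-1)+\gamma^-(\zeta^{-1}-1)}\prod_i\frac{1+\beta_i^+(\zeta-1)}{1-\alpha_i^+(\zeta-1)}\cdot\frac{1+\beta_i^-(\zeta^{-1}-1)}{1-\alpha_i^-(\zeta^{-1}-1)} .$$

**Corollary.** *The irreducible admissible representations of $(U(\infty)\times U(\infty),U(\infty))$ correspond bijectively to the following data: an extreme character, an irreducible representation of $\prod_{x\in\mathbb R\setminus\{0,-1\}}U(k_x)$, and four arbitrary partitions. Here $k_x$ is the multiplicity of $x$ in the list*
$$\alpha_i^+,\qquad-\beta_i^+,\qquad-1+\beta_i^-,\qquad-1-\alpha_i^-.$$

**Method.** We first prove that a canonical dense subspace consists of smooth vectors. This combines elliptic regularity with the tail-squaring idea behind Fernique's theorem. Invariant theory then forces $\mathfrak g$ to act by a Wick formula, whose coefficients represent a decorated Brauer category. Positivity determines all such representations.

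The asymptotic spherical function and the Fock constructions are Olshanski's ideas. The integrality argument follows ideas of Doplicher–Roberts [DR] and Okounkov [Ok]. Fock spaces of species appear in [GM].

## 2. Automatic smoothness

### 2.1. The asymptotic spherical function

Say that $g\in\tilde G$ is *supported on* $I\subset\mathbb N$ if it is a product of exponentials of matrices with rows and columns in $I$. Elements with disjoint supports commute. Let $g^{[n]}$ be the copy of $g$ shifted by $n$ coordinates. Let $O_S\subset K_S$ be the subgroup coming from real skew matrices. Any relabelling of finitely many coordinates outside $S$ is realized by conjugation in $O_S$.

Let $T$ be admissible. If $x,y$ are $K_S$-fixed, then $\langle T(g^{[n]})x,y\rangle$ is eventually constant in $n$. Hence $T(g^{[n]})$ has a weak limit, and this limit is central in $T(\tilde G)''$.

Call $T$ **homogeneous** if all these limits are scalars $\varphi(g)$. Factor representations are homogeneous, and so are tensor products of homogeneous representations.

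Assume now that $T$ is homogeneous. Conjugation in $O_S$ gives
$$\langle T(g)x,y\rangle=\varphi(g)\langle x,y\rangle\quad\text{if }x,y\in H^{O_S}\text{ and $g$ is supported off }S.\tag2$$
The function $\varphi$ is invariant under relabelling and equals $1$ on $K_\emptyset$. So (2) gives $H^{O_S}=H^{K_S}$.

A central element $z$ satisfies $z^{[n]}=z$, and therefore
$$T(z)=\varphi(z).\tag3$$
In particular, $T|_{O_\emptyset}$ is a representation of $SO(\infty)$.

### 2.2. Restriction to $SO(\infty)$

A *species* $M$ assigns a Hilbert space $M_S$ to each finite $S\subset\mathbb N$, and functorially a unitary to each bijection. A family of operators is *natural* if it is compatible with bijections. Write $(l\to i)$ for the bijection that replaces $l$ by $i$, and put $M_d=M_{\{1,\dots,d\}}$. Define
$$\Gamma(M)=\bigoplus_{d\ge0}\big((\ell^2)^{\otimes d}\otimes M_d\big)^{\mathfrak S_d}.$$

For $\xi\in M_S$ and finitely supported real vectors $\mathbf v=(v_r)_{r\in S}$, let $[\mathbf v;\xi]$ be $\sqrt{|S|!}$ times the symmetrization of $\bigotimes v_r\otimes\xi$. Then
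$$\langle[\mathbf v;\xi],[\tilde{\mathbf v};\tilde\xi]\rangle=\sum_{\pi:S\xrightarrow{\sim}\tilde S}\langle\pi\xi,\tilde\xi\rangle\prod_r(v_r,\tilde v_{\pi(r)}).$$
Let $\mathcal D$ be the span of these vectors. We identify $M_S$ with a closed subspace of $\Gamma(M)$ by $\xi\mapsto[(e_r)_{r\in S};\xi]$.

We use the **Kirillov–Olshanski theorem** [O1, Nee]. It says that a representation of $SO(\infty)$ with $\bigcup H^{O_S}$ dense is a direct sum of the Schur modules $\mathbb S_\lambda(\ell^2)$, and that these are irreducible and pairwise inequivalent.

Thus $H=\Gamma(M)$ for some species $M$. The $SO(\infty)$-intertwiners between such spaces are the uniformly bounded natural maps of species.

**Proposition 1.** *In a homogeneous admissible representation, every vector of $\mathcal D$ is smooth for every $\tilde G(N)$.*

*Proof.* Fix $0\ne\xi\in M_d$, put $r=d+2$, and take $N\ge2r$. Let $F$ be the span of the vectors $[e_{i_1},\dots,e_{i_d};\xi]$ with all $i_a\le N$. It is finite-dimensional and $SO(N)$-invariant.

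*Step 1: a spectral decomposition.* Let $Y$ run through a fixed basis of $\mathfrak g(2)$. Let $Y_1,\dots,Y_r$ be its commuting copies on the coordinate pairs $\{2p-1,2p\}$. Let $\mu_Y$ be the probability measure with Fourier transform $\varphi(\exp sY)$, and put
$$q(s)=\max_Y\mu_Y\{y:|y|>s\}^{1/2}.$$
Then $q(s)\to0$ as $s\to\infty$.

For each spanning vector of $F$, at least two of the coordinate pairs miss its indices. By (2), the joint spectral distribution of the corresponding two $Y_p$ in this vector is $\mu_Y\otimes\mu_Y$. So the spectral projection of $\{\min_p|Y_p|>s\}$ has norm at most $Cq(s)^2$ on $F$. Every unit vector $x\in F$ therefore splits as
$$x=x_0+x_1+\dots+x_r,\qquad\|x_0\|\le Cq(s)^2,\qquad\|Y_p^mx_p\|\le s^m\quad(p,m\ge1).\tag4$$

*Step 2: an elliptic operator.* For even $m$, consider the left-invariant differential operator on $\tilde G(N)$
$$L=\sum_Y\int_{SO(N)}\operatorname{Ad}(k)(Y_1^m\cdots Y_r^m)\,dk .$$
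The $SO(N)$-conjugates of $\mathfrak g(2)$ span $\mathfrak g(N)$. So for $0\ne\zeta\in\mathfrak g(N)^*$ there is a $Y$ such that none of the analytic functions $k\mapsto\zeta(\operatorname{Ad}(k)Y_p)$ vanishes identically. Since $SO(N)$ is connected, their product does not vanish identically either. Hence $L$ is elliptic of order $mr$. It is also a finite linear combination of conjugates of the operators $Y_1^m\cdots Y_r^m$.

Put $U_x(g)=T(g)x$, and write $W^k$ for the local $L^2$ Sobolev spaces of $H$-valued functions. Apply (4) and its conjugates. This writes $LU_x$ as a term of size $O(q(s)^2)$ in $W^{-mr}$ plus a term of size $O(s^m)$ in $W^{m-mr}$.

A properly supported parametrix of $L$ now gives, for $s\ge1$,
$$U_x=U^0+U^1,\qquad U^0=O(q(s)^2)\text{ in }W^0,\qquad U^1=O(s^m)\text{ in }W^m.$$
The scalar estimates apply here by tensoring with $H$. Take the $m$th difference along right translation by $\exp\delta Z$, for any $Z\in\mathfrak g(N)$. Since $T$ is unitary, we get
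$$\|(T(\exp\delta Z)-1)^mx\|\le C\big((\delta s)^m+q(s)^2\big),\qquad0<\delta\le1\le s.\tag5$$

*Step 3: iteration.* Take for $x$ a normalized spanning vector, and for $Z$ a copy $Y_p$ that misses its indices. The mean of $|e^{i\delta y}-1|^{2m}$ over $0<\delta<1/R$ is bounded below, uniformly for $|y|\ge R$. So squaring and averaging (5) gives
$$q(R)\le C\big((s/R)^m+q(s)^2\big),\qquad R,s\ge1 .$$

Put $s_{n+1}=s_n^{3/2}$, $z_n=2Cq(s_n)$ and $b_n=4C^2s_n^{-m/3}$. Then $z_{n+1}\le\max(b_{n+1},z_n^2)$. For large $s_0$ we have $z_0\le\frac12$ and $b_n^2\le b_{n+1}$. By induction, $z_n\le\max(b_n,2^{-2^n})$.

Thus $q(s_n)=O(s_n^{-m/3})$, and monotonicity gives $q(s)=O(s^{-2m/9})$. Since $m$ is arbitrary, $q$ decays faster than any power.

With $s=\delta^{-1/2}$, the left side of (5) is now $O(\delta^{m/2})$ for all $x\in F$, all $Z$ and all even $m$. The same averaging shows that $x$ lies in the domain of every power of every $Z$. Elliptic regularity for $\sum Z^{2p}$, with $Z$ running over a basis, shows that $U_x$ is smooth. ∎

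## 3. From representations to Brauer systems

### 3.1. The Wick formula

For $a\in A$ and finitely supported real vectors $v,w$, put
$$X(v,w;a)=a\,vw^{\mathsf T}-a^\tau wv^{\mathsf T},\qquad X_{ij}(a)=X(e_i,e_j;a).$$
The $X_{ij}(a)$ span $\mathfrak g_{\mathbb C}$, subject only to linearity in $a$ and $X_{ij}(a)=-X_{ji}(a^\tau)$. Also $X_{ij}(a)^*=X_{ji}(a^*)$. For distinct $i,j,l$,
$$[X_{ij}(a),X_{jl}(b)]=X_{il}(a\circ b),\qquad[X_{ij}(a),X_{ji}(b)]=X_{ii}(a\circ b)-X_{jj}(b\circ a).\tag6$$

**Lemma 2.** *Let $Z(w_1,\dots,w_p):\mathcal D\to\Gamma(M)$ be multilinear in the $w_i$ and $SO(\infty)$-covariant, with adjoints defined on $\mathcal D$. For fixed $\xi,\tilde\xi$, the form*
$$\langle Z(\mathbf w)[\mathbf v;\xi],[\tilde{\mathbf v};\tilde\xi]\rangle$$
*is a linear combination of products of inner products, indexed by perfect matchings of its vector arguments. No matching that joins two $v$'s or two $\tilde v$'s occurs. The coefficient of a matching is obtained by substituting distinct basis vectors for its pairs.*

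*Proof.* The expansion and the formula for the coefficients are the first fundamental theorem of invariant theory for $SO(N)$ with $N$ large [W].

Suppose a matching joins two $\tilde v$'s. Substitute $e_n$ for that pair and let $n\to\infty$. The vector $[\tilde{\mathbf v};\tilde\xi]$ tends weakly to zero while the other vector is fixed, so the coefficient vanishes. For two $v$'s, use the adjoint. ∎

By Proposition 1, the lemma applies to the action of $X(v,w;a)$ in a homogeneous representation. It gives
$$
\begin{aligned}
X(v,w;a)[\mathbf v;\xi]={}&c(a)(v,w)[\mathbf v;\xi]+[\mathbf v,v,w;C_{ij}(a)\xi]\\
&+\sum_r(w,v_r)[\mathbf v^{r\to v};N_r(a)\xi]-\sum_r(v,v_r)[\mathbf v^{r\to w};N_r(a^\tau)\xi]\\
&+\sum_{r\ne s}(v,v_r)(w,v_s)[\mathbf v|_{S\setminus\{r,s\}};D_{rs}(a)\xi].
\end{aligned}\tag7
$$
Here $\xi\in M_S$, the new indices $i,j\notin S$ carry $v,w$, and $\mathbf v^{r\to v}$ has $v$ in place of $v_r$.

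The coefficients are the following blocks of the operators.

- $C_{ij}(a)$ is the block $M_S\to M_{S\cup\{i,j\}}$ of $X_{ij}(a)$.
- $D_{ij}(a)=C_{ji}(a^*)^*$ is the block of $X_{ij}(a)$ in the opposite direction.
- $(r\to i)N_r(a)$ is the block $M_S\to M_{(S\setminus r)\cup i}$ of $X_{ir}(a)$.
- $c(a)$ is the block $M_S\to M_S$ of $X_{ii}(a)$. By (2), it is a scalar, namely a derivative of $\varphi$.

They are natural, and they are bounded by the closed graph theorem. They satisfy
$$N_r(a)^*=N_r(a^*),\quad C_{ij}(a)=-C_{ji}(a^\tau),\quad c(a^\tau)=-c(a),\quad c(a^*)=\overline{c(a)}.\tag8$$

Conversely, any natural bounded coefficients that are linear in $a$ and satisfy (8) define, by (7), a $*$-preserving linear map $\mathfrak g_{\mathbb C}\to\operatorname{End}\mathcal D$. Indeed, in degree $d$ the first $N$-term is $\sum_r(vw^{\mathsf T})_r\otimes N_r(a)$, and the second is similar. The $C$-term is $\sqrt{(d+1)(d+2)}$ times a symmetrized insertion. The $D$-term is the adjoint of a $C$-term.

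If the coefficients are bounded uniformly in $S$, this description also gives
$$\|X_{ij}(a)x\|\le\mathrm{const}(a)\,(d+2)\|x\|\qquad(x\in\mathcal D\text{ of degree}\le d).\tag9$$

**Lemma 3.** *The map defined by (7) is a Lie homomorphism if and only if the operators $N,C,D$ with disjoint indices commute and*
$$D_{jl}(b)C_{ij}(a)=(l\to i)\big(N_l(a)N_l(b)-N_l(a\circ b)\big),\tag{L1}$$
$$N_i(a)C_{il}(b)+N_l(b^\tau)C_{il}(a)=C_{il}(a\circ b),\tag{L2}$$
$$D_{ij}(a)C_{ji}(b)-D_{ji}(b)C_{ij}(a)=c(a\circ b-b\circ a).\tag{L3}$$

*Proof.* Apply Lemma 2 with $p=4$ to the difference between the commutator and the image of the bracket. It suffices to test the blocks $M_S\to M_{\tilde S}$ of $[X_{ij}(a),X_{kl}(b)]$ in which each index occurs exactly twice among $i,j,k,l,S,\tilde S$. Note that for $i\ne j$, $X_{ij}(a)$ changes the multiplicities of $e_i$ and $e_j$ by $\pm1$ each and preserves the others.

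If $i=j$, then $X_{ii}(a)$ contributes only the scalar $c(a)$, and there is no condition. The same holds if $k=l$. If all four indices are distinct, we get the commutativity assertion.

In the remaining cases, the symmetry $X_{ij}(a)=-X_{ji}(a^\tau)$ reduces the relation to (6). In the first relation of (6), the case $l\in S$, $i\in\tilde S$ is (L1), and the case $i,l\in\tilde S$ is (L2). The other two cases follow from these by the same symmetry and by taking adjoints. The second relation of (6) is (L3). ∎

### 3.2. Brauer systems

A **Brauer system** consists of a nonzero species $M$, a linear functional $\nu$ on $\mathcal T$, and natural bounded operators
$$\pi_i(f):M_S\to M_S\ \ (i\in S),\qquad B_{ij}:M_S\to M_{S\cup\{i,j\}}\ \ (i\neq j,\ i,j\notin S),$$
subject to the following axioms.

- (B1) Each $\pi_i$ is a unital $*$-representation of $\mathcal T$. Operators $\pi,B,B^*$ with disjoint indices commute.
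- (B2) $B_{ji}=\varepsilon B_{ij}$ and $\pi_i(f)B_{ij}=\pi_j(f')B_{ij}$.
- (B3) $B_{lj}^*B_{ij}=(l\to i)\pi_l(h)$ for $l\in S$.
- (B4) $B_{ij}^*\pi_i(f)B_{ij}=\nu(f)$.

The functional $\nu$ is positive, and (B2) gives $\nu(f')=\nu(f)$. It is a trace, because $\nu(fg)$ and $\nu(gf)$ both equal $B_{ij}^*\pi_i(f)\pi_j(g')B_{ij}$.

Since $B_{lj}^*\pi_i(f)B_{ij}=(l\to i)\pi_l(fh)$, we have
$$\|\pi_l(fh)\|^2\le\nu(1)\,\nu(f^*f).\tag{10}$$
In particular $\|\pi_l(t^2)\|\le\nu(1)+1$. Also $\|B_{ij}\|^2\le\nu(1)$. Both bounds are uniform in $S$.

**Proposition 4.** *Let $c$ be as in §1.2(a), and let $M$ be a Brauer system with $\nu(uau^{-1})=\nu(a)$ for $a\in A_0$. For $a=a_0+a_1$ put*
$$N_i(a)=\pi_i(a_0+ta_1),\qquad C_{ij}(a)=\pi_i(a_1u^{-1})B_{ij}.\tag{11}$$

1. *Formula (7) integrates to an admissible representation $\Gamma_c(M)$.*
2. *Every nonzero homogeneous admissible representation has this form, with $c$ and $\nu$ determined by $\varphi$.*
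3. *Two such representations are disjoint unless their $c$ and $\nu$ agree. In that case their intertwiners are the bounded morphisms of Brauer systems.*

*Proof.* (1) By (B2), we have $C_{ij}(a_0ub_0)=\pi_i(a_0)\pi_j(b_0^\tau)B_{ij}$ for even $a_0,b_0$. This gives (8), and it gives (L1)–(L3) when $a$ or $b$ is even.

Now let $a=a_0u$ and $b=u^{-1}b_0$. Then (L1) reduces to (B3), and (L2) reduces to (B2) with $f=tu$. For odd $a,b$, (L3) reads
$$\nu\big(u(ab-ba)u^{-1}\big)=0.\tag{12}$$
Since $\nu$ is a trace, (12) is equivalent to our assumption on $\nu$. By Lemma 3, $\mathfrak g$ acts on $\mathcal D$ by skew-symmetric operators.

By (9), a product of $p$ basis elements of $\mathfrak g(n)$, applied to a unit vector of degree $d$, has norm at most $C^p(d+2)(d+4)\cdots(d+2p)$. So $\mathcal D$ consists of analytic vectors. A skew-symmetric representation on a dense invariant domain of analytic vectors integrates uniquely to the simply connected group [Nel, FSSS].

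The group $K_S$ fixes $[\mathbf v;\xi]$ whenever all $v_r$ are supported in $S$. Hence the representation is admissible.

(2) Start from the coefficients in (7). Since $M_S\subset H^{K_S}$, both $C$ and $c$ vanish on $A_0$. The action of $SO(\infty)$ gives $N_i(1)=1$. By (L1), $N_i(a)N_i(b)=N_i(ab)$ if $a$ or $b$ is even.

The algebra $\mathcal T$ is the skew polynomial ring over $A_0$ in the variable $tu$. So there is a $*$-representation $\pi_i$ that extends $N_i|_{A_0}$ and has $\pi_i(tu)=N_i(u)$. Put $B_{ij}=C_{ij}(u)$. Then (B1) holds by Lemma 3, and (8) gives $B_{ji}=\varepsilon B_{ij}$.

Relation (L2) with one even argument gives (11), and also the second part of (B2) for $f\in A_0$. With $a=b=u$ it gives that part for $f=tu$, and hence for all $f$. Relation (L1) with $a=u$, $b=u^{-1}$ is (B3).

For distinct $i_1,\dots,i_r\notin S$, formula (7) shows that the block $M_S\to M_S$ of $X_{i_1i_2}(a_1)X_{i_2i_3}(a_2)\cdots X_{i_ri_1}(a_r)$ is
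$$D_{i_1i_2}(a_1)\,N_{i_2}(a_2)\cdots N_{i_2}(a_{r-1})\,C_{i_2i_1}(a_r).\tag{13}$$
By (2), this block is a scalar derivative of $\varphi$, independent of $S$. Taking $a_1=u^{-1}$ and $a_r=u$ proves (B4). Finally, (L3) gives (12) and shows that $c$ is a trace.

(3) An intertwiner is a bounded natural map of species. It commutes with $\mathfrak g$ on $\mathcal D$, and hence with all coefficients in (7). Conversely, a morphism of systems commutes with $\mathfrak g$ on analytic vectors, and hence with $\tilde G$. ∎

## 4. The structure of Brauer systems

Apply the spectral theorem to the positive operator $\pi_i(t^2)$, which commutes with $\pi_i(\mathcal T)$. This extends $\pi_i$ to sums of functions $\psi(t)f(t)$ on $[0,\infty)$, where $f\in\mathcal T$ and $\psi$ is a locally bounded scalar Borel function. The extension is well defined because $\pi_i(tu)$ vanishes on $\ker\pi_i(t^2)$. The functional $\nu$, the axioms and (10) extend by bounded convergence.

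Call the operators $\pi_i(f)B_{ij}$ *creators* and their adjoints *annihilators*. Call bijections and the operators $\pi_i(f)$ *neutral*.

**Lemma 5 (normal ordering).** *Every word in these operators can be rewritten as*
$$(\text{scalar})\,(\text{creators})\,(\text{neutral operators})\,(\text{annihilators}).$$
*The rewriting depends on the system only through the values of $\nu$ on products of the labels, their images under $'$ and $*$, and $h$. In particular, a word $M_S\to M_S$ that involves no index of $S$ is a scalar determined by these values.*

*Proof.* By naturality, (B1) and (B2), a neutral operator to the left of a creator is absorbed by it or moves past it. The adjoint statement holds for annihilators.

Consider an annihilator to the left of a creator. If they share no index, they commute. If they share one, their product is neutral, by (B1)–(B3). If they share two, their product is a scalar, by (B2) and (B4). Induct on the length of the word. ∎

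**Lemma 6.** *The functional of a Brauer system has the form $\sum\nu_\sigma\operatorname{tr}\sigma$, and (P1) and (P3) hold. Each $\pi_i(t^2)$ is diagonalizable.*

*Proof.* Let $e$ be a projection in the extended algebra. Suppose that on its support $h$ has constant sign $\eta$ and $|h|$ is bounded away from zero. Put $\hat B_{ij}=\pi_i(e|h|^{-1/2})B_{ij}$ and $k=\nu(e/|h|)$. Then
$$\hat B_{ij}^*\hat B_{ij}=k,\qquad\hat B_{ij}^*\,(i\ l)\,\hat B_{ij}=\eta\,\pi_l(e),$$
where $(i\ l)$ is the transposition.

Let $x=\hat B_{i_1j_1}\cdots\hat B_{i_mj_m}\xi$, with $\xi$ a unit vector. Let $w$ be a permutation of $i_1,\dots,i_m$ with $n(w)$ cycles. Removing one pair at a time gives $\langle wx,x\rangle=\eta^{m-n(w)}k^{n(w)}$. The operator $p=\frac1{m!}\sum_w(-\eta)^{m-n(w)}w$ is an orthogonal projection. Therefore
$$0\le\langle px,x\rangle=\binom km\qquad\text{for all }m,$$
and so $k$ is a nonnegative integer.

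First take $e=1_I(t)$. The measure $I\mapsto\nu(1_I/|h|)$ is integer-valued on every compact interval where $h\ne0$, so it is atomic there. Hence $\nu$ is concentrated on a countable set of values of $t$. Include in this set the zero of $h$, if there is one. By (10), the spectral measure of each $\pi_i(t)$ is concentrated on the same set.

Each fibre of $\mathcal T$ is $A$ or $A_0$, and $\nu$ is a positive trace invariant under $'$. This gives the stated form of $\nu$, and (P1). Taking for $e$ a minimal projection in the block $\operatorname{End}V_\sigma$ shows that $k_\sigma$ is an integer.

It remains to treat type Sp. Take such a minimal $e$, and a partial isometry $g$ with $gg^*=e$ and $g^*g=e'$. The tensor $(g\otimes1)\omega_\sigma$ lies in the line $eV_\sigma\otimes eV_\sigma$, so it is symmetric. Thus $g'=\theta_\sigma g$. The operators $P_{ij}=|h_\sigma|^{-1/2}\pi_i(g)B_{ij}$ therefore satisfy
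$$P_{ji}=-\eta P_{ij},\qquad P_{ij}^*P_{ij}=k_\sigma,\qquad P_{lj}^*P_{ij}=\eta\,(l\to i)\pi_l(e).$$

Let $y_m$ be the result of applying to $\xi$ the Pfaffian of $(P_{ij})$ on $2m$ new indices. If $\eta=-1$, use instead the unsigned sum over perfect matchings. Call the first two new indices $1,2$, and apply $P_{12}^*$.

The terms containing the pair $\{1,2\}$ give $k_\sigma y_{m-1}$. The remaining terms give each term of $y_{m-1}$ exactly $2(m-1)$ times, with coefficient $-1$. Hence
$$\|y_m\|^2=(2m-1)!!\;k_\sigma(k_\sigma-2)\cdots(k_\sigma-2m+2).$$
This is nonnegative for all $m$ only if $k_\sigma$ is even. ∎

Call a vector *primitive* if all annihilators kill it. The primitive vectors of $M_d$ form a closed submodule $M_d^\circ$ for the algebra $\mathcal W_d=\mathcal T^{\otimes d}\rtimes\mathfrak S_d$. By Lemma 6, it is a direct sum of modules over finite-dimensional quotients of $\mathcal W_d$.

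By Clifford theory, $M_d^\circ$ is then a direct sum of copies of the pairwise inequivalent irreducible modules
$$R_\Lambda=\operatorname{Ind}_{\prod\mathfrak S_{|\lambda_\sigma|}}^{\mathfrak S_d}\ \bigotimes_\sigma\big(V_\sigma^{\otimes|\lambda_\sigma|}\otimes[\lambda_\sigma]\big),\qquad\sum_\sigma|\lambda_\sigma|=d .$$
Here $[\lambda_\sigma]$ is the Specht module, twisted by the sign character when $h_\sigma<0$. At this stage $\Lambda$ is not assumed to satisfy (1).

**Lemma 7.** *A primitive copy of $R_\Lambda$ generates an irreducible Brauer system $L(\nu,\Lambda)$. Its isomorphism class determines, and is determined by, $(\nu,\Lambda)$. Its only primitive vectors are those of the generating copy and its relabellings. Every Brauer system is the direct sum of the systems generated by the irreducible summands of the spaces $M_d^\circ$.*

*Proof.* By Lemma 5, the subsystem generated by a primitive module $R$ is spanned by products of creators applied to relabelled vectors of $R$. So its lowest component is $R$, and it has no primitive vectors of higher degree.

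Let $F_1,F_2$ be words and $\xi_1,\xi_2$ primitive vectors. To compute $\langle F_1\xi_1,F_2\xi_2\rangle$, put $F_2^*F_1$ in normal order. The result contributes only if it has no creators or annihilators.

It follows that $\nu$ and $R$ determine all inner products in the subsystem. It also follows that primitive submodules generate orthogonal subsystems if they are orthogonal or have different degrees.

If $R$ is irreducible, every endomorphism of the subsystem is scalar on $R$, and hence scalar. So the subsystem is irreducible.

Finally, the orthogonal complement of all the subsystems obtained is itself a subsystem. If it were nonzero, its lowest component would be primitive, which is impossible. ∎

## 5. Which systems exist

Fix $\nu$ satisfying (P1) and (P3). Write $\nu=\nu^{\rm r}+\nu^{\rm s}$ and $\Lambda=(\Lambda^{\rm r},\Lambda^{\rm s})$ for the regular and singular parts.

### 5.1. The Fock system

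Let $E=\bigoplus_{\sigma\text{ regular}}V_\sigma\otimes\mathbb C^{k_\sigma}$. Split it as $E_+\oplus E_-$ according to the sign of $h$, and regard $E_-$ as odd. Put $M_d=E^{\otimes d}$, with permutations acting by the Koszul sign rule. Let $\pi_i$ act on the $i$th factor.

Let $J_\sigma\in\mathbb C^{k_\sigma}\otimes\mathbb C^{k_\sigma}$ be the standard symmetric tensor in types U and O, and the standard skew tensor in type Sp. In type U, normalize $\omega_{\sigma'}$ to be $\varepsilon\operatorname{sgn}(h_\sigma)$ times the flip of $\omega_\sigma$. Put
$$\omega=\sum_\sigma|h_\sigma|^{1/2}\,\omega_\sigma\otimes J_\sigma\in E\otimes E,\qquad B_{d+1,d+2}\,\xi=\xi\otimes\omega .$$
The sum converges by (P1).

The vector $\omega$ is even, its signed flip is $\varepsilon\omega$, and $(f\otimes1)\omega=(1\otimes f')\omega$. This gives (B1) and (B2).

We can also write $\omega=\sum_\alpha|h_\alpha|^{1/2}x_\alpha\otimes y_\alpha$, where $(x_\alpha)$ and $(y_\alpha)$ are orthonormal bases of eigenvectors of $h$ with eigenvalues $h_\alpha$. So (B4) holds with the functional $\operatorname{tr}_E(f|h|)=\nu^{\rm r}(f)$. The contraction in (B3) gives $|h|$ times the Koszul sign, which is $h$.

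Thus $M$ is a Brauer system. The group $\mathcal G_\nu$ acts on it through the spaces $\mathbb C^{k_\sigma}$, acting dually at $\sigma$ and $\sigma'$ in type U. A vector is primitive exactly when it is traceless with respect to all the $J_\sigma$.

We use the classical **theorem on traceless tensors** ([W]; for mixed tensors see [Ko]). For $O(k)$ and $USp(k)$, the traceless tensors in $(\mathbb C^k)^{\otimes n}$ decompose as the sum of the products of the Specht module of $\lambda$ with $\rho_\lambda$. The sum runs over the partitions $\lambda$ of $n$ satisfying (1), each occurring once. The same holds for mixed tensors of $U(k)$, with pairs of partitions. As the degree varies, the representations $\rho$ so obtained are all the irreducible ones, without repetition.

Hence $\bigoplus_dM_d^\circ=\bigoplus R_{\Lambda^{\rm r}}\otimes\rho_\Lambda$, summed over the $\Lambda^{\rm r}$ satisfying (1). By Lemma 7,
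$$M=\bigoplus_{\Lambda^{\rm r}}L(\nu^{\rm r},\Lambda^{\rm r})\otimes\rho_\Lambda.\tag{14}$$

Suppose that (P2) also holds. It then holds for $\nu^{\rm r}$ and $\nu^{\rm s}$ separately. We define
$$\mathcal F_\nu=\Gamma_0(M)=\operatorname{Sym}(\ell^2\otimes E_+)\otimes{\textstyle\bigwedge}(\ell^2\otimes E_-).$$
On this space, (7) is quadratic in the usual creation and annihilation operators.

### 5.2. The singular factors

Let $Q$ be the finite-dimensional GNS space $L^2(\mathcal T,\nu^{\rm s})$. Give it the two actions $\pi_1(f)g=fg$ and $\pi_2(f)g=gf'$. Let the transposition act by $g\mapsto\varepsilon g'$.

Let $M_S$ be the direct sum, over the perfect matchings of $S$, of the tensor product of one copy of $Q$ for each pair. Let $B_{ij}$ adjoin the pair $(i,j)$ with the vector $1\in Q$. Axioms (B1), (B2) and (B4) are immediate, and both sides of (B3) vanish.

This system is generated by $M_\emptyset=\mathbb C$, so it is $L(\nu^{\rm s},\emptyset)$. When (P2) holds, call the associated representation, with $c=0$, $\mathcal P_\nu$. Its space is the bosonic Fock space over $(\ell^2\otimes\ell^2\otimes Q)^{\mathfrak S_2}$.

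Next, place $R_{\Lambda^{\rm s}}$ in a single degree and put $B_{ij}=0$. Since $h$ acts by zero, this is a Brauer system, namely $L(0,\Lambda^{\rm s})$. Call the associated representation, with $c=0$, $\mathcal S_\Lambda$.

### 5.3. Tensor products

For Brauer systems $M$ and $\tilde M$, put
$$(M\otimes\tilde M)_S=\bigoplus_{S=S_1\sqcup S_2}M_{S_1}\otimes\tilde M_{S_2},\qquad B_{ij}=B_{ij}\otimes1+1\otimes B_{ij}.$$
Let $\pi_i$ act on the factor containing $i$. This is a Brauer system, and the functionals add. By (7), it corresponds to the tensor product of representations.

**Proposition 8.** *The system $L(\nu,\Lambda)$ exists if and only if $\Lambda$ satisfies (1). In that case*
$$L(\nu,\Lambda)=L(\nu^{\rm r},\Lambda^{\rm r})\otimes L(\nu^{\rm s},\emptyset)\otimes L(0,\Lambda^{\rm s}).\tag{15}$$

*Proof. Sufficiency.* In the product on the right, annihilators with regular labels act only on the first factor. Those with singular labels act only on the second. So the primitive vectors are spanned by products of primitive vectors, and they form a single copy of $R_\Lambda$. Lemma 7 gives (15).

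*Necessity.* Suppose that $R_\Lambda$ is primitive in a system $M$ with functional $\nu$, and that (1) fails at the regular orbit $\{\sigma,\sigma'\}$. Let $z$ be the central projection of this orbit. If $\nu_\sigma=0$, then (10) gives $\pi_i(z)=0$. The partitions on the orbit are then empty, and (1) holds. So $\nu_\sigma>0$.

Let $n$ be the total size of the partitions on the orbit, and let $I$ be a set of $n$ indices. Let $p$ be the minimal central projection of $(z\mathcal T)^{\otimes I}\rtimes\mathfrak S_I$ that corresponds to these partitions. Put
$$\Delta=\sum_{i\ne j\in I}\ \sum_f\pi_i(f)B_{ij}B_{ij}^*\pi_i(f^*),$$
where $f$ runs over a basis of $z\mathcal T$.

Consider first the Fock system of $\nu(z\,\cdot)$. Its components are finite-dimensional, and $\ker\Delta$ is its primitive subspace on $I$. Since (1) fails, the theorem on traceless tensors shows that $p$ kills this subspace. Choose a polynomial $\psi$ with $\psi(0)=1$ that vanishes at the nonzero eigenvalues of $\Delta$. Then $F=p\,\psi(\Delta)$ is zero in this Fock system.

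We transfer this identity to $M$. Take a disjoint copy $\{\bar i\}$ of $I$, and put
$$\hat F=F\prod_{i\in I}\pi_i(z)B_{i\bar i}.$$
By Lemma 5, $\hat F^*\hat F$ is a scalar that depends only on $\nu|_{z\mathcal T}$. It vanishes in the Fock system. Hence $\hat F=0$ on every $M_S$ with $S$ disjoint from the indices used.

Now let $S$ contain a third copy $\tilde I=\{\tilde i\}$ of $I$. By (B1) and (B3),
$$0=\Big(\prod_{i\in I}B_{\tilde i\bar i}^*\Big)\hat F=h_\sigma^{\,n}\,F\,\Big(\prod_{i\in I}\pi_i(z)\Big)(\tilde I\to I).$$
So in $M$, the operator $F$ vanishes on the range of $\prod_{i\in I}\pi_i(z)$.

But after relabelling, $R_\Lambda$ contains a nonzero vector $\xi$ with $p\xi=\xi$. It lies in that range and is primitive, so $F\xi=\xi$. This is a contradiction. ∎

## 6. Proofs of the Theorem and the Corollary

**Part 1.** Put $T_{c,\nu,\Lambda}=\Gamma_c(L(\nu,\Lambda))$. It exists by Propositions 4 and 8. These representations are irreducible and pairwise inequivalent by Lemma 7 and Proposition 4(3). The product formula follows from (7), (14) and (15).

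**Part 2.** Let $T$ be homogeneous and admissible. By Proposition 4, $T=\Gamma_c(M)$, and $\nu$ satisfies (P2). By Lemma 6, it also satisfies (P1) and (P3). By Lemma 7 and Proposition 8, $T$ is a direct sum of representations $T_{c,\nu,\Lambda}$. Factor representations and tensor products of irreducible ones are homogeneous, so all three assertions follow.

**Part 3.** The space of $K$-fixed vectors is $M_\emptyset$. It is nonzero exactly when $\Lambda$ is empty.

For large $n$, the representation $g\mapsto T_{c,\nu,\Lambda}(g^{[n]})$ has a nonzero $K$-fixed vector. It is admissible and homogeneous with the same $\varphi$, and hence with the same $c$ and $\nu$. By the proof of part 2, it contains $T_{c,\nu,\emptyset}$. So $\varphi$ does not depend on $\Lambda$.

The kernel of $\tilde G\to G$ is central, and by (3) it acts through $\varphi$. This proves the descent criterion. For $\kappa\le0$, $G(n)$ deformation retracts onto $K(n)$. The kernel then lies in $K_\emptyset$, where $\varphi=1$. ∎

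**Proof of the Corollary.** By part 3, the pairs $(c,\nu)$ that descend to $G$ correspond to the irreducible spherical representations, and hence to the extreme characters. It remains to compute $\nu$ from $\Phi$.

Choose the minimal projection $p\in A_0\cong\mathbb C^2$ for which $X_{ij}(p(1+u)/2)$ is the matrix unit $E_{ij}$ in the first copy of $\mathfrak{gl}_\infty$. Each orbit $\{\sigma,\sigma'\}$ has two points, and exactly one of them has $\sigma(p)=1$. Label the orbit by the number $x\in\mathbb R$ with $\sigma(tu)=1+2x$.

Then $h_\sigma=4x(1+x)$. All regular orbits have type U, and there are four singular points. For $r\ge2$, (13) shows that the expectation of $E_{12}E_{23}\cdots E_{r1}$ in the spherical vector is
$$\tfrac14\sum_x\nu_x(1+x)^{r-2}.\tag{16}$$

This expectation is also the coefficient of $s_1\cdots s_r$ in $\det\Phi(g)$, where
$$g=(1+s_1E_{12})(1+s_2E_{23})\cdots(1+s_rE_{r1}).$$
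With $J=\sum_{i<r}s_iE_{i,i+1}$, we have $g=(1-J)^{-1}(1+s_rE_{r1})$. So $\det g=1$ and
$$\det(1-x(g-1))=1-x(1+x)^{r-1}s_1\cdots s_r .$$

Up to a power of $\zeta$, each rational factor of $\Phi$ is $(1-x(\zeta-1))^{\pm1}$, with $x$ in the stated list. It contributes $|x(1+x)|(1+x)^{r-2}$ to the coefficient. The exponential factor contributes $\gamma^++\gamma^-\delta_{r,2}$.

Compactly supported measures are determined by their moments. Comparison with (16) therefore gives $\nu_0=4\gamma^+$, $\nu_{-1}=4\gamma^-$, and $\nu_x=k_x|h_\sigma|$ for $x\ne0,-1$. The Corollary now follows from the Theorem. ∎

## References

- [B] R. Boyer, *Infinite traces of AF-algebras and characters of $U(\infty)$*, J. Operator Theory 9 (1983).
- [DR] S. Doplicher, J. Roberts, *A new duality theory for compact groups*, Invent. Math. 98 (1989).
- [FSSS] M. Flato, J. Simon, H. Snellman, D. Sternheimer, *Simple facts about analytic vectors and integrability*, Ann. Sci. École Norm. Sup. 5 (1972).
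- [GM] M. Guţă, H. Maassen, *Symmetric Hilbert spaces arising from species of structures*, Math. Z. 239 (2002).
- [Ko] K. Koike, *On the decomposition of tensor products of the representations of the classical groups*, Adv. Math. 74 (1989).
- [Nee] K.-H. Neeb, *Unitary representations of unitary groups*, arXiv:1308.1500.
- [Nel] E. Nelson, *Analytic vectors*, Ann. of Math. 70 (1959).
- [Nes] N. Nessonov, *A complete classification of the admissible representations of infinite-dimensional classical matrix groups*, arXiv:funct-an/9704002.
- [Ok] A. Okounkov, *On the representations of the infinite symmetric group*, arXiv:math/9803037.
- [OO] A. Okounkov, G. Olshanski, *Asymptotics of Jack polynomials as the number of variables goes to infinity*, IMRN (1998); *Limits of BC-type orthogonal polynomials as the number of variables goes to infinity*, arXiv:math/0606085.
- [O1] G. Olshanski, *Unitary representations of the infinite-dimensional classical groups $U(p,\infty)$, $SO_0(p,\infty)$, $Sp(p,\infty)$ and the corresponding motion groups*, Funct. Anal. Appl. 12 (1978).
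- [O2] G. Olshanski, *Unitary representations of infinite-dimensional pairs $(G,K)$ and the formalism of R. Howe*, Dokl. Akad. Nauk SSSR 269 (1983), 33–36; full version in Adv. Stud. Contemp. Math. 7 (1990), 269–463.
- [O3] G. Olshanski, *The problem of harmonic analysis on the infinite-dimensional unitary group*, J. Funct. Anal. 205 (2003).
- [P] D. Pickrell, *Separable representations for automorphism groups of infinite symmetric spaces*, J. Funct. Anal. 90 (1990); *Mackey analysis of infinite classical motion groups*, Pacific J. Math. 150 (1991).
- [U] Y. Ueda, *Spherical representations of $C^*$-flows I*, arXiv:2010.15324; *Spherical representations for $C^*$-flows III: Weight-extended branching graphs*, arXiv preprint (2023).
- [VK] A. Vershik, S. Kerov, *Characters and factor representations of the infinite unitary group*, Soviet Math. Dokl. 26 (1982).
- [V] D. Voiculescu, *Représentations factorielles de type II$_1$ de $U(\infty)$*, J. Math. Pures Appl. 55 (1976).
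- [W] H. Weyl, *The Classical Groups*, Princeton University Press, 1946.
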